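\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HH}{\mathsf H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\jv}{\langle v\rangle}

\begin{document}

\title[Stable topology under Ricci and integral Ricci bounds]{Stable topology of non-collapsed manifolds with Ricci or integral Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which families of closed manifolds satisfy uniform bounds $\Ric\geq-(n-1)$, $\diam\leq D$, $\vol\geq v$ after multiplication by a sphere. They are the families whose members admit $2$-connected maps to finitely many finite complexes. The answer is the same for integral Ricci curvature. Necessity strictly strengthens Anderson's finiteness theorem for fundamental groups. Sufficiency gives a stable converse of that theorem for all groups whose classifying space has finite skeleta.
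\end{abstract}

\maketitle

\section{Introduction}

We study the topology of closed Riemannian manifolds whose Ricci curvature is bounded below, pointwise or in the integral sense. For an $n$-manifold $M$, let $\Ric_-$ be the negative part of the lowest eigenvalue of the Ricci tensor. For $p>\frac n2$ put
$$\bar k(p)=\sup_{x\in M}\left(\frac1{\vol B_1(x)}\int_{B_1(x)}\Ric_-^p\right)^{\frac1p}.$$
This is the quantity $\bar k(0,p,1)$ of \cite{Ch}. A pointwise lower Ricci bound makes it as small as we wish after rescaling.

The metric structure of manifolds with small $\bar k(p)$ is now well understood. Petersen-Wei \cite{PW1} proved volume comparison. The almost rigidity theorems of Cheeger-Colding \cite{CC} were extended by Petersen-Wei \cite{PW2} and Tian-Zhang \cite{TZ} in the non-collapsing case, and in general by Chen \cite{Ch}, who used the estimates of Dai-Wei-Zhang \cite{DWZ}. Carron-Mondello-Tewodrose \cite{CMT} then showed that a bounded conformal change gives a pointwise Bakry-\'Emery bound.

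Much less is known about what this structure says about the manifolds themselves. Under the bounds
\begin{equation}\label{class}
\Ric\geq-(n-1),\qquad \diam\leq D,\qquad \vol\geq v>0,
\end{equation}
Anderson \cite{An} proved that only finitely many fundamental groups occur. Perelman \cite{Pe} showed that the second Betti number is unbounded when $n=4$ (see also \cite{Me}). Without the volume bound there are many more constructions, such as \cite{SY,HNW,RT,Zh}. These results give one restriction and particular families of examples. They do not tell us what all the restrictions are.

In this paper we find all of them, up to multiplication by a sphere. Closed manifolds and finite complexes are assumed connected. A map is \emph{$2$-connected} if it is an isomorphism on $\pi_1$ and onto on $\pi_2$.

\begin{Thm}[Finiteness]\label{finite}
Given $n\geq3$ and $p>\frac n2$, there is $\delta(n,p)>0$ with the following property. For all $D,v>0$ there are finitely many finite complexes such that every closed $n$-manifold with
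\begin{equation}\label{iclass}
\bar k(p)\leq\delta(n,p),\qquad \diam\leq D,\qquad\vol\geq v
\end{equation}
admits a $2$-connected map to one of them.
\end{Thm}

The main result is that stably there is no other restriction.

\begin{Thm}[Realization]\label{real}
Given a finite complex $P$, $m\geq3$ and $l\geq 9m+12$, there are $D,v>0$, depending only on $P,m,l$, with the following property. If a closed smooth $m$-manifold $M$ admits a $2$-connected map to $P$, then $M\times S^l$ carries a metric satisfying \eqref{class} with $n=m+l$.
\end{Thm}

For $l\geq3$ the inclusion $M\to M\times S^l$ is $2$-connected. So the two theorems give the following.

\begin{Thm}[Stable classification]\label{classif}
For a family $\mathcal F$ of closed smooth $m$-manifolds, $m\geq3$, the following are equivalent.

{\rm(1.3.1)} For some $l\geq3$, $p>\frac{m+l}2$ and $D,v>0$, each $M\times S^l$ with $M\in\mathcal F$ has a metric satisfying \eqref{iclass}.

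{\rm(1.3.2)} For every $l\geq9m+12$ there are $D,v>0$ such that each $M\times S^l$ with $M\in\mathcal F$ has a metric satisfying \eqref{class}.

{\rm(1.3.3)} There are finitely many finite complexes such that each $M\in\mathcal F$ admits a $2$-connected map to one of them.
\end{Thm}

A group is of type $F_m$ if it has a classifying space with finite $m$-skeleton. Finite groups, virtually polycyclic groups, hyperbolic groups and fundamental groups of closed aspherical manifolds are of type $F_m$ for all $m$. Taking $P$ to be this skeleton, we get a converse of Anderson's theorem.

\begin{Cor}\label{conv}
Let $\mathcal F$ be a family of closed smooth $m$-manifolds, $m\geq3$, with fundamental groups of type $F_m$. Then {\rm(1.3.2)} holds if and only if these groups fall into finitely many isomorphism classes.
\end{Cor}

\begin{Rem}
(1.5.1) The assumption on the groups cannot be dropped, so Theorem~\ref{finite} is strictly stronger than Anderson's theorem. Stallings' group $\Gamma=\ker(F_2\times F_2\times F_2\to\Z)$ is finitely presented and $H_3(\Gamma;\mathbb Q)$ has infinite dimension \cite{St}. Take larger and larger finite $3$-dimensional subcomplexes of $B\Gamma$, and the boundaries of their regular neighborhoods in $\R^7$. These are $6$-manifolds $M_i$ with $\pi_1(M_i)=\Gamma$ for which the rank of $H_3(M_i;\mathbb Q)\to H_3(\Gamma;\mathbb Q)$ tends to infinity. They violate (1.3.3).

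(1.5.2) Theorem~\ref{real} is a stable statement. We do not decide which families satisfy \eqref{class} without the sphere factor, and we have not tried to optimize $l$.
\end{Rem}

As in Perelman's examples, the topology that varies with $M$ will be placed at a very small scale, near the singular set of a space of definite size. For a general fundamental group, two requirements conflict. The singular set must carry all of $P$, because $M$ may carry the higher homology of $P$. The thick part must map into every $M$, so it may carry only a $2$-complex. We use a manifold $B$ modelled on $P$ as the singular set, and let the fibers over $B$ shrink conically along a skeleton of codimension three. The thick part then lies over the complement of this skeleton. At the small scale we remove another set of codimension three, which depends on $M$ but has bounded local complexity.

The use of a small sphere fiber to gain Ricci curvature and close off a boundary goes back to Sha-Yang \cite{SY} and Anderson \cite{An}. Its relation to weighted curvature is explained in \cite{Lo}, and surgery in that setting is studied in \cite{RT}. Superharmonic conformal factors are used to gain curvature in \cite{CMT}.

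Section 2 collects the tools we need, and Section 3 proves Theorem~\ref{finite}. Section 4 constructs a topological model for $M$, and Section 5 the conical metrics. Section 6 removes the set of codimension three and completes the proof of Theorem~\ref{real}.

\section{Preliminaries}

\subsection{Integral Ricci curvature}
We will use three known results.

\begin{Thm}\label{known}
Given $n\geq3$ and $p>\frac n2$, there are $\delta_0,C,N>0$ such that the following hold for $n$-manifolds.

{\rm(2.1.1)} \cite{PW1} If $\bar B_1(x)$ is compact and $\int_{B_1(x)}\Ric_-^p\leq\delta_0^p\vol B_1(x)$, then $\vol B_1(x)\leq C$.

{\rm(2.1.2)} \cite{PW1,DWZ} If $M$ is closed and $\bar k(p)\leq\delta_0$, then $\vol B_R(x)\leq C(R/r)^n\vol B_r(x)$ for $r\leq R\leq1$. For $t\leq1$ the heat kernel satisfies $H_t(x,y)\leq C\vol(B_{\sqrt t}(x))^{-1}e^{-d(x,y)^2/Ct}$.

{\rm(2.1.3)} \cite{CMT} If $M$ is closed and $\sup_x\int_0^1\!\int_MH_t(x,y)\Ric_-(y)\,dy\,dt\leq\frac1{3(n-2)}$, then there is a function $0\leq u\leq C$ such that $(M,e^{2u}g,e^{2u}d\vol)$ has $N$-Bakry-\'Emery Ricci curvature at least $-C$.
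\end{Thm}

In (2.1.3) the function is $C^2$, and we may smooth it at the cost of enlarging $C$.

\subsection{Warped products}
Write
$$\HH\chi=\frac{\Hess\chi}\chi,\qquad\Ric_q^\chi=\Ric-q\,\HH\chi.$$
We call $\chi$ a weight of dimension $q$. On $Y\times_hS^d$, with $\chi$ a function on $Y$, the tensor $\Ric^\chi_q$ has no mixed part. Its horizontal part and its vertical eigenvalue are
\begin{equation}\label{warp}
\Ric_Y-d\,\HH h-q\,\HH\chi,\qquad (d-1)\frac{1-|\nabla h|^2}{h^2}-\frac{\Delta h}h-q\frac{\langle\nabla h,\nabla\chi\rangle}{h\chi}.
\end{equation}
If $\omega$ is a linear coordinate on $S^d$, then $\HH(h\omega)$ is smooth across $\omega=0$. It has no mixed part, equals $\HH h$ horizontally, and has vertical eigenvalue $(|\nabla h|^2-1)/h^2$. So a weight $h\omega$ of dimension $c$ has the same effect in \eqref{warp} as replacing $d$ by $d+c$.

If $t-\log(h/\psi)$ is constant, direct differentiation gives
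\begin{equation}\label{hom}
\HH\big(\psi e^{\beta(t)}\big)=(1-\beta')\HH\psi+\beta'\,\HH h+\big(\beta''-\beta'(1-\beta')\big)dt^2.
\end{equation}
On a manifold of dimension $b$, replacing $(g,\chi)$ by $(e^{2f}g,e^{\lambda f}\chi)$ changes $\Ric_q^\chi$ by
\begin{equation}\label{conf}
-(b-2+q\lambda)\Hess f+2q(1-\lambda)\,df\cdot d\log\chi-\big(\Delta f+q\langle d\log\chi,df\rangle\big)g+O(|df|^2).
\end{equation}
Products of $1$-forms are symmetric products.

We often compare a construction with its flat model by \emph{freezing coefficients}. Curvature is a smooth function of the $2$-jets of the metric and of the logarithms of the weights. A smooth function satisfies
$$|\Psi(X,Y)-\Psi(X,0)-\Psi(0,Y)+\Psi(0,0)|\leq C|X||Y|$$
on bounded sets. Suppose a background has bounded derivatives at scale $\ell$, and we perturb it by functions whose $2$-jets at a scale $\rho\leq\ell$ have size $E\leq C$. Then the curvature changes as it would on the frozen background, up to an error
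\begin{equation}\label{freeze}
O\big(E/(\rho\,\ell)\big).
\end{equation}

\subsection{Cubical complexes}
Let $1/\epsilon$ be an integer. The \emph{shifted grid} is the cubical grid in $\R^k$ with vertex set $\epsilon(\Z+\frac12)^k$. It is dual to the grid with vertex set $\epsilon\Z^k$. The next lemma uses descending links as in \cite{BB}. For simple homotopy theory we refer to \cite{Co}.

\begin{Lem}\label{cube}
Let $W=\{f\leq1\}\subset\R^k$ be a compact domain, where $f$ is a Morse function defined near $W$, with distinct critical values and with regular values $0,1$. After a $C^0$-small isotopy, the following hold for some arbitrarily small $\epsilon$. Let $Z_t$ be the union of the cubes of the shifted grid with all vertices in $\{f\leq t\}$.

{\rm(2.2.1)} For $t=0,1$, the inclusion of $Z_t$ in a slightly larger sublevel set is a simple homotopy equivalence.

{\rm(2.2.2)} If all critical points in $\{0<f<1\}$ have index at least $2$, there is a subcomplex $A$ that collapses to $Z_0$, with $Z_0\cup Z_1^{(1)}\subset A\subset Z_0\cup Z_1^{(2)}$.
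\end{Lem}

\begin{proof}
By an isotopy, arrange that each critical point $y$ is a vertex of some shifted grid and that $f=f(y)+\sum\pm(x_i-y_i)^2$ near $y$. This persists when $\epsilon$ is divided by $3$. Take $\epsilon$ small and add the vertices in order of increasing $f$, each with the cubes of which it is the last vertex.

At a non-critical vertex, $f$ is strictly monotone in some coordinate on the whole star. The descending link is then a cone, and adding the vertex is a sequence of elementary expansions. At a critical vertex of index $j$ we add a small $j$-disc of the descending manifold, and the link is $S^{j-1}$.

Near a regular value, the complexes $Z_t$ and the sublevel sets are interleaved, and the inclusions within each family are homotopy equivalences. Hence so are the inclusions between the families. Across a critical value both families gain one cell up to simple homotopy, and these cells correspond. Additivity of torsion gives (2.2.1).

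For (2.2.2), every vertex outside $Z_0$ has a non-empty connected descending link. Choose a spanning tree in it, and add only the descending edges and the squares given by the edges of the tree. This is again a sequence of elementary expansions.
\end{proof}

\section{Finiteness for integral Ricci curvature}

We first extend Anderson's counting argument \cite{An} to local covers under integral bounds.

\begin{Lem}\label{count}
There are $\delta,C>0$ and $R_0\geq3$, depending on $n,p$, with the following property. Let $M$ be closed with $\bar k(p)\leq\delta$, let $\hat M\to M$ be a local isometry, and let $\bar B_{R_0}(\hat x)\subset\hat M$ be compact. Then each $y\in M$ has at most $C/\vol B_1(y)$ preimages in $B_2(\hat x)$.
\end{Lem}

\begin{proof}
By (2.1.2) and H\"older's inequality, $\int H_t(x,y)\Ric_-(y)dy\leq C\delta t^{-n/2p}$. So (2.1.3) applies when $\delta$ is small. Its conclusion lifts to $\hat M$. For $R_0$ large, the weighted Bishop-Gromov inequality gives $\vol B_3(\hat x)\leq C\vol B_1(\hat x)$.

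Let $\nu(y)$ be the number of preimages in question. From each of them, lift the minimal geodesics of length less than $1$ that start at $y$. Up to null sets this gives disjoint copies of $B_1(y)$, so
$$\nu(y)\vol B_1(y)\leq\vol B_3(\hat x).$$
When $y$ is the image $x$ of $\hat x$, these copies cover $B_1(\hat x)$. Hence
$$\int_{B_1(\hat x)}\Ric_-^p\leq\nu(x)\,\delta^p\vol B_1(x)\leq C\delta^p\vol B_1(\hat x).$$
For small $\delta$, (2.1.1) bounds $\vol B_1(\hat x)$, and therefore $\vol B_3(\hat x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
By volume comparison, unit balls in $M$ have a definite volume, and a maximal $\frac12$-separated set has boundedly many points. For points $x,y$ of this set, consider paths from $x$ to $y$ of length less than $2$. Call two of them equivalent if their lifts to the universal cover $\tilde M$ are homotopic, with fixed ends, in $B_{R_0+1}(\tilde x)$. Lemma~\ref{count}, applied to the universal cover of this ball, bounds the number of classes.

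Build a $2$-complex $K$ and a map $K\to M$ as follows. The vertices are the points of the separated set, and there is one edge for each class. Attach a $2$-cell along each closed edge path of at most three edges whose lift bounds a disc of diameter at most $10R_0$ in $\tilde M$. Map the cell by such a disc. Only finitely many complexes $K$ arise.

We claim that $\pi_1(K)\to\pi_1(M)$ is an isomorphism. Join every point of $M$ to a vertex by a path of length at most $\frac12$. A path of length less than $1$ then determines an edge, and any path determines an edge path after subdivision. By the choice of $2$-cells, the class of this edge path is unchanged by refining the subdivision or by moving across a small triangle. This defines a homomorphism $\pi_1(M)\to\pi_1(K)$. It is inverse to the given one, as we see by halving each edge. The argument also shows that elements of bounded displacement in $\tilde M$ have bounded word length.

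Fix $K$ and put $\Gamma=\pi_1(K)$. For non-empty $\Lambda\subset\Gamma$, let $E(\Lambda)$ be the join of $n+1$ copies of $\Lambda$, which is $(n-1)$-connected. Let $E_R$ be the union of the $E(\Lambda)$ over all $\Lambda$ of word diameter at most $R$. The group $\Gamma$ acts freely and cocompactly on $E_R$. Fix an equivariant map $\tilde K\to E(\Gamma)$, independent of $M$.

Triangulate $M$ finely, make $K\to M$ cellular, and pass to the universal cover of the mapping cylinder. Each cell has bounded diameter in $\tilde M$, so we can assign to it equivariantly a nearby element of $\Gamma$. Extend the fixed map equivariantly, one skeleton at a time. Inductively, the boundary of a cell is sent into $E(\Lambda)$, where $\Lambda$ is a word ball of bounded radius about its element. We extend over the cell inside $E(\Lambda)$. So for some $R$ depending only on $K,n,p,D,v$, the fixed map $K\to E_R/\Gamma$ factors through $M$ up to homotopy.

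Attach finitely many $2$-cells to $E_R/\Gamma$ to get a complex $P'$ with fundamental group $\Gamma$. The cokernel of $\pi_2(K)\to\pi_2(P')$ is $H_2(\tilde P',\tilde K)$. The lower relative homology vanishes, so this is a finitely generated $\Z\Gamma$-module \cite{Wa}. Kill it with finitely many $3$-cells to get $P$. Then $K\to P$ is $2$-connected, and hence so is $M\to P$.
\end{proof}

\section{The topological model}

From now on we prove Theorem~\ref{real}. Put
$$k=2m+4,\qquad J=k-2,\qquad q=m+l-k-2J.$$
The assumption on $l$ says that $q\geq2J$.

\subsection{The base manifold}
We first absorb the tangent bundle into $P$, as in Kreck's normal $1$-types \cite{Kr}.

\begin{Lem}\label{reduce}
It suffices to treat the case where $P\subset\R^k$ is a subcomplex of the grid $2\Z^k$ of dimension at most $k-3$, and $TM$ is stably the pull-back of a fixed vector bundle $E\to P$ of rank $q+1$.
\end{Lem}

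\begin{proof}
The class $w_1(M)$ comes from $P$. Suppose $w_2(M)$ vanishes on $\ker(\pi_2M\to\pi_2P)$. Since $\pi_3(P,M)\to H_3(P,M)$ is onto, $w_2(M)$ then also comes from $P$. Let $P'$ be the homotopy fiber product of $P$ and $BO$ over $K(\Z_2,1)\times K(\Z_2,2)$. Otherwise, take the fiber product over $K(\Z_2,1)$.

In both cases $M\to P'$ is $2$-connected, and $TM$ comes stably from $P'$. There are finitely many such $P'$. Each fibers over $P$ with fiber $BSpin$ or $BSO$, so it has finite skeleta up to homotopy. Pass to the $m$-skeleton and thicken it to a domain in $\R^{2m+1}$. Then apply (2.2.1), translate and rescale.
\end{proof}

Let $\zeta_0$ be a smooth even function supported in $[-\frac23,\frac23]$. Assume it is non-increasing on $[0,1]$, with $\zeta_0(t)+\zeta_0(1-t)=1$ there. Put
$$\Phi(x)=\sum_{y\in P\cap\Z^k}\prod_i\zeta_0(x_i-y_i),\qquad B=\{(x,s)\in\R^{k+1}:\ s^2=\Phi(x)-a_0\},$$
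where $a_0\in(0,1)$ is a regular value of $\Phi$. The hypersurface $B$ is compact and stably parallelizable. Its projection lies in a neighborhood that retracts to $P$, which gives a map $B\to P$.

The function $\Phi$ does not depend on $x_i$ where $x_i$ is within $\frac13$ of an integer. So the induced metric $g_0$ is locally a product, with all such coordinates as flat factors. Also $\Phi=1$ on $U=\{d_\infty(\cdot,P)<\frac13\}$. We identify $U$ with the flat upper sheet of $B$ above it. Let
$$S_0=\{\text{at least three of the }x_i\text{ are integers}\}\subset B.$$

\begin{Lem}\label{bulk}
The inclusion $U\setminus S_0\to B\setminus S_0$ is a homotopy equivalence. Both spaces have the homotopy type of a finite $2$-complex.
\end{Lem}

\begin{proof}
Let $e$ be an open cell of the grid $\Z^k$ of codimension at most $2$. If $\bar e\cap P=\emptyset$, then neither $U$ nor $B$ has points over $e$.

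Otherwise $\bar e\cap P$ is a union of faces through one vertex, and it misses the opposite vertex because $\dim P\leq k-3$. So $U\cap e$ is contractible. Identify $e$ with a Euclidean space, one coordinate at a time. Along each diagonal line from the first vertex to the second, $\Phi$ decreases from $1$ to $0$ and crosses $a_0$ transversally. So the part of $B$ over $e$ is a Euclidean space.

Both spaces are therefore unions of contractible strata with product neighborhoods, indexed by the same partially ordered set. Both are equivalent to its order complex, compatibly with the inclusion. This complex has dimension at most $2$.
\end{proof}

\subsection{A model containing the fine $2$-skeleton}
Let $G\subset B$ be the set where at most two of the $x_i$ are at distance less than $\epsilon/2$ from $\Z$. It is the complement of an open regular neighborhood of $S_0$. In $U$ it is a subcomplex of the shifted grid, and it contains the $2$-skeleton.

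\begin{Prop}\label{model}
Let $M\to P$ be $2$-connected. For some arbitrarily small $\epsilon$ there are polyhedra $C_1,C_2\subset B$, with $C_1\subset G\cap C_2$, such that the following hold.

{\rm(4.3.1)} Each $C_j$ agrees with $G$ outside a compact subset of $U$. In $U$ it is a subcomplex of the shifted grid that contains the $j$-skeleton.

{\rm(4.3.2)} The double mapping cylinder of $G\leftarrow C_1\to C_2$ is simple homotopy equivalent to $M$, compatibly with the maps to $P$.
\end{Prop}

\begin{proof}
Let $K\subset U\setminus S_0$ be an embedded $2$-complex whose inclusion is a homotopy equivalence. Since $S_0$ has codimension three, $\pi_1K=\pi_1P$. Since $M\to P$ is $2$-connected, $K\to P$ lifts up to homotopy to a map $K\to M$, which is an isomorphism on $\pi_1$.

By cell trading \cite{Co}, this map extends to a homotopy equivalence $K'\to M$, where $K'$ is obtained from $K$ by attaching cells of dimensions $2,\dots,m$. By adding $2$-cells and $3$-cells we can prescribe its torsion. Choose it so that the induced equivalence $G\cup_KK'\to M$ is simple. This condition does not depend on $\epsilon$.

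By general position, thicken the map $K'\to P\simeq U$ to handlebodies $W_0\subset W\subset U$. Here $W_0$ is a neighborhood of $K$ that misses $S_0$, and $W$ is obtained from $W_0$ by attaching handles of index at least $2$. Lemma~\ref{cube} gives complexes $Z_0\subset A\subset Z_1$, and $A\subset G$.

Let $C_1$ be obtained from $G$ by deleting all open cubes that have a face in $Z_1\setminus A$. Let $C_2=C_1\cup Z_1$. Since $A\supset Z_1^{(1)}$, (4.3.1) holds. Since $C_1\cap Z_1=A$, the double mapping cylinder is simple homotopy equivalent to $G\cup_AZ_1$. As $A$ collapses to $Z_0$, this is simple homotopy equivalent to $G\cup_{Z_0}Z_1$, and so to $G\cup_KK'$.
\end{proof}

\section{Conical metrics along the skeleton}

Nothing in this section depends on $M$. All constants, including those implied by $\asymp$, are independent of the small parameter $r$. We reduce each $x_i$ modulo $1$ to $(-\frac12,\frac12]$. Put $\ell_0=1$, and for $1\leq j\leq J$ put
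$$\ell_j=r+\text{the $(k-j+1)$-th smallest of }|x_1|,\dots,|x_k|.$$
Thus $\ell_J\asymp r+d(\cdot,S_0)$. A metric $g_B\asymp g_0$ is \emph{controlled at scale $\ell$} if its $i$-th $g_0$-derivatives are $O(\ell^{-i})$ for each $i\geq1$. A positive function is controlled if the derivatives of its logarithm satisfy the same bounds. Let $\omega_a$ be the height function on the $a$-th copy of $S^2$.

\begin{Prop}\label{cone}
There is a metric $\bar g=g_B+\sum_{a=1}^J\psi_a^2g_{S^2}$ on $B\times(S^2)^J$, with $g_B$ and the $\psi_a$ controlled at scale $\ell_J$ and with $\psi_a\asymp\ell_a$, such that each $z_a=\psi_a\omega_a$ satisfies
$$\Ric_q^{z_a}\geq\big(c\,r^{1/4}\ell_J^{-9/4}-C\big)\bar g.$$
\end{Prop}

\begin{proof}
We treat the strata of $S_0$ in order of increasing dimension, and add one factor $S^2$ after each stage. Before stage $j$, where $0\leq j\leq J$, put $\ell=\ell_j$ and $Q=q+2(J-j)$. We assume that we have a metric $g=g_B+\sum_{a\leq j}\psi_a^2g_{S^2}$, with $\psi_a\asymp\ell_a$, and functions $\psi\asymp\ell$ and $\kappa\asymp1$ on $B$. All of these are controlled at scale $\ell$. With $y_i=\kappa x_i$, we assume the following.

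\smallskip
(a) For $|I|\leq k-j$, the data are invariant under the group $O(I)$ of orthogonal transformations of $x_I$ on the set $V_I=\{|y_I|<c\psi\}$. The orbits have radius $|y_I|$.

(b) Let $\chi$ be $\psi$, or some $z_a$ with $a\leq j$, or some $y_i$ restricted to $V_{\{i\}}$. Then $\Ric_Q^\chi\geq(c\,r^{1/4}\ell^{-9/4}-C)g$. On vectors tangent to the $O(I)$-orbits in $V_I$, also $\Ric_Q^\chi\geq(c\,\ell^{-2}-C)g$.
\smallskip

For $j=0$ take $g=g_0$ and $\psi=\kappa=1$. The case $j=J$ gives the proposition. Now let $j<J$ and $|I|=k-j=d+1$, so that $d\geq2$. Put $h=|y_I|$. We change the data in the tube
$$T_I=\{h<R\psi,\ |x_i|>r\text{ for all }i\notin I\}.$$
For small $R$, every $|x_i|$ with $i\notin I$ is at least $\ell/2$ on $T_I$. So these tubes are disjoint. In $T_I$ we have $g=g_H+h^2g_{S^d}$, and we call the directions of $g_H$ horizontal.

\smallskip\noindent\emph{Step 1. The modification.}
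The parameters are chosen in the order $\theta,L,\tau,\eta,R,\delta$. The number $L$ is large and the others are small. Put
$$t=\log\frac h{\delta\psi},\qquad v=\frac h{\delta\eta r},\qquad\jv=\sqrt{1+v^2}.$$
Note that $v\geq ce^t/\eta$.

Fix a smooth non-increasing function $\sigma_0$ that equals $1$ exactly on $(-\infty,0]$ and equals $e^{-t}$ for large $t$. Let $\zeta$ be a non-increasing function of $h/R\psi$, equal to $1$ below $\frac12$ and to $0$ near and above $1$. With $\gamma=1/(4k+4Q)$, put
$$\sigma(t)=\zeta\,\sigma_0(\theta t),\qquad\alpha(t)=-\gamma\int_t^\infty\sigma(1-\sigma),\qquad\beta(t)=-\int_t^\infty\sigma.$$
If $\theta\leq\frac14$ is small, there is $C_0\geq2$, independent of $R,\delta$, such that
\begin{equation}\label{slow}
|\sigma'|\leq\sigma,\qquad-\alpha\geq2Q\sigma\qquad\text{where }h\leq R\psi/C_0.
\end{equation}
We call the rest of $T_I$ the shell. For $t\leq0$, the function $\beta-t$ is constant, and so is $e^\alpha=:c_0$. These constants converge as $\delta\to0$, and $c_0$ has a positive limit. So the choices below are uniform in $\delta$. Put
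$$\hat h=c_0v+(1-c_0)v\jv^{-1/4},\qquad\hat\psi=L+\jv,$$
$$A=\alpha+\zeta\log\frac{\hat h}{c_0v},\qquad W=\beta+\zeta\log\frac{\hat\psi}v,\qquad F=\zeta\tau\jv^{-1/4}.$$
The functions $\alpha,\beta$ create a narrow cone, and the other terms round off its tip.

Let $s\in[0,1]$ be a product of cut-off functions of $|x_i|/r$, $i\notin I$, each vanishing near and below $1$ and equal to $1$ above $2$. Taking fourth powers, we get $|\nabla s|\leq Cs^{3/4}/r$ and $|\nabla^2s|\leq Cs^{1/2}/r^2$. Define
$$\tilde g=e^{2sF}\big(g_H+e^{2sA}h^2g_{S^d}\big),\qquad\tilde\psi=e^{s(W+F)}\psi,\qquad\tilde\kappa=e^{s(A+F)}\kappa.$$
Thus $\tilde z_a=e^{sF}z_a$. For $t\leq0$ we have $A=\log(\hat h/v)$ and $W=\log(r\hat\psi/\psi)+\mathrm{const}$. So the new data are smooth at $h=0$. We will estimate
$$\tilde{\mathcal R}=\widetilde{\Ric}-c_1\HH\tilde\psi-c_2\HH\tilde y_i-c_3\HH\tilde z_a,\qquad i\in I,$$
for $(c_1,c_2,c_3)=(Q,0,0)$, $(2,Q-2,0)$ and $(2,0,Q-2)$. Put $d'=d+c_2$. The corresponding old tensor $\mathcal R$ is a convex combination of the tensors in (b).

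\smallskip\noindent\emph{Step 2. The flat model.}
Suppose that the background is flat, that $\psi$, $z_a$ and $s$ are constant, and that we are outside the shell. Dots denote $h\partial_h$. First omit $F$. By \eqref{warp}, $\tilde{\mathcal R}$ vanishes in the directions along the axis. Its radial and vertical eigenvalues, multiplied by $h^2$, are at least $s\mathsf X$ and $s\mathsf Y$ respectively, where
\begin{align*}
\mathsf X&=-d'(\ddot A+\dot A+\dot A^2)-c_1(\ddot W-\dot W+\dot W^2),\\
\mathsf Y&=-2(d'-1)A-\ddot A-(2d'-1)\dot A-c_1\dot W-(d'\dot A^2+c_1\dot A\dot W)_+.
\end{align*}
Here we used $s^2\leq s$ and $e^{-2sA}\geq1-2sA$. Let $\mathsf X_0,\mathsf Y_0$ be these expressions for $(A,W)=(\alpha,\beta)$. The choice of $\gamma$ and \eqref{slow} give
\begin{equation}\label{outer}
\mathsf X_0\geq|\sigma'|+\sigma(1-\sigma),\qquad\mathsf Y_0\geq-2\alpha-2Q\sigma\geq\sigma.
\end{equation}
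The first inequality holds in the shell too.

For $t\leq0$ we have $\mathsf X_0=0$ and $\mathsf X=v^2(-d'\hat h''/\hat h-c_1\hat\psi''/\hat\psi)$. Also
$$-\hat h''/\hat h\geq c\jv^{-9/4},\qquad\hat\psi''/\hat\psi\leq\jv^{-3}/L,\qquad-\tfrac14\leq\dot A\leq0.$$
Concavity of $\hat h$ gives $\mathsf Y\geq-2A-Q\dot W$, and $\dot W\leq\min(1,v^2/L)$. The function $-A$ is comparable to $v^2$ near $0$ and increases to $-\log c_0\geq2Q$. So for $L$ large,
\begin{equation}\label{XY}
\mathsf X\geq\mathsf X_0+c\,v^2\jv^{-9/4},\qquad\mathsf Y\geq c\,\sigma v^2\jv^{-2}.
\end{equation}

For $t\geq0$ and $\eta$ small, $v$ is large and $v^{-1/4}\ll\sigma$. In $\mathsf X-\mathsf X_0$, the rounding of $h$ contributes at least $cv^{-1/4}$, since its cross term with $\dot\alpha$ is non-negative. The rounding of $\psi$ contributes $O(L/v)$. Also $\mathsf Y-\mathsf Y_0=O(v^{-1/4})$. So \eqref{XY} holds here as well.

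Now restore $F$, using \eqref{conf} with $\lambda=1$. On radial functions, the weighted Laplacian is $\partial_h^2+\frac\mu h\partial_h$, where $\mu=d'(1+s\dot A)+c_1s\dot W\geq\frac32$. We have
$$-\big(\partial_v^2+\tfrac\mu v\partial_v\big)\jv^{-1/4}\geq\tfrac1{16}\jv^{-9/4}.$$
This gives positivity along the axis. For small $\tau$, the other changes are absorbed by \eqref{XY}. Put $\rho=h+\delta\eta r$ and $\Theta=\rho^{-2}\jv^{-1/4}$. In the model we have shown
\begin{equation}\label{modelbound}
\tilde{\mathcal R}\geq s\big(\mathsf X_0\,dt^2+c\,\Theta g\big)\ \text{ horizontally},\qquad\tilde{\mathcal R}\geq cs\big(\sigma\rho^{-2}+\Theta\big)g\ \text{ vertically}.
\end{equation}

\smallskip\noindent\emph{Step 3. The region where $s\equiv1$.}
First make only the change given by $(\alpha,\beta)$. By \eqref{warp} and \eqref{hom}, the new horizontal tensor is exactly
$$\Ric-(c_1-\varsigma)\HH\psi-(c_2+\varsigma)\HH h-c_3\HH z_a+\mathsf X_0\,dt^2,\qquad\varsigma=d'\alpha'+c_1\sigma\in[0,c_1].$$
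Horizontally $\HH h=\HH y_i$. So this is a convex combination of the tensors in (b), plus $\mathsf X_0dt^2\geq0$. There is no error term, which is what allows the stratum to run into the earlier cones.

Next add the terms involving $v$. Outside the shell, \eqref{freeze} and \eqref{modelbound} show that they add at least $(c-CR)\Theta g$ horizontally. Vertically, the total change is at least $(c-CR)(\sigma\rho^{-2}+\Theta)g$. Fix $R$ so small that both are positive.

In the shell, as $\delta\to0$, the horizontal loss is $o(r^{1/4}\ell^{-9/4})$ and the vertical loss is $o(\ell^{-2})$. Both are absorbed by (b).

\smallskip\noindent\emph{Step 4. The region where $s$ varies.}
Here $\ell\asymp r$, so $\mathcal R\geq(c\ell^{-2}-C)g$, and the changes in the shell are again absorbed. Elsewhere $v\asymp e^t$. So $A,W,F$ and their derivatives at scale $\rho$ are $O(\sigma)$, and the radial term in \eqref{modelbound} is at least $cs\sigma\rho^{-2}$.

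We have $\Hess h=O(h/\ell^2)$ horizontally, because $-\HH h$ is a curvature component. Expand \eqref{warp} and \eqref{conf}. On a unit vector $X$, the tensor $\tilde{\mathcal R}-\mathcal R$ differs from the model by at most
$$\frac{Cs^{3/4}}{\rho\,\ell}\Big(\sigma|dh(X)|+\sigma|X^{\mathrm{vert}}|+\jv^{-1/4}\Big)+\frac{Cs^{1/2}\sigma}{\ell^2}.$$
By the Cauchy-Schwarz inequality and \eqref{modelbound},
$$\tilde{\mathcal R}\geq\mathcal R+\big(cs\Theta-Cs^{1/2}\sigma\ell^{-2}\big)g.$$
Where $s^{1/2}\sigma$ is below a small constant, the negative term is absorbed by $\mathcal R$. Elsewhere $s\geq c$ and $t\leq C$, so $s\Theta\geq c\delta^{-2}\ell^{-2}$. This absorbs the negative term for small $\delta$.

\smallskip\noindent\emph{Step 5. Adding a sphere.}
Fix $\delta$. In the tubes we have $\tilde\psi\asymp r+h\asymp\ell_{j+1}$ and $\Theta\asymp r^{1/4}\ell_{j+1}^{-9/4}$. Outside the regions $\{s=1,\ t\leq0\}$ we have $\ell_{j+1}\asymp\ell_j$. So the new data are controlled at scale $\ell_{j+1}$, and $\tilde{\mathcal R}$ satisfies both bounds in (b) at that scale. After decreasing $c$, a set $V_{I'}$ meets $T_I$ only if $I'\subset I$. So (a) persists.

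Add a factor $S^2$ of radius $\psi_{j+1}=\eta'\tilde\psi$. By \eqref{warp}, on the old directions each new tensor $\Ric_{Q-2}^\chi$ is one of the tensors $\tilde{\mathcal R}$. This includes the case $\chi=z_{j+1}$. On the new sphere it is at least $(\eta'^{-2}-C)\tilde\psi^{-2}$. For $\chi=\tilde y_i$ this uses that $\tilde\psi$ is even in $x_i$. Taking $\eta'$ small completes the induction.
\end{proof}

We now restrict to a product of hemispheres,
$$\Omega=\{z_1,\dots,z_J\geq0\}=B\times(S^2_+)^J,\qquad b=\dim\Omega=k+2J.$$
Its faces are totally geodesic for $\bar g$. We combine the $z_a$ into a single weight.

\begin{Prop}\label{weight}
There is $\delta>0$ such that, with $r=\epsilon/\delta$, the following holds for all small $\epsilon$. We have $\psi_J\geq3\epsilon$. There are functions $0<f\leq1$ and $\phi\asymp\min_a(z_a+\epsilon)$ on $\Omega$ such that $g=e^{2f}\bar g$ satisfies
$$\Ric_q^\phi\geq\big(c\,\epsilon^{1/2}\phi^{-5/2}-C\big)g.$$
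The $i$-th derivatives of $f$ and $\log\phi$ are $O(\phi^{-i})$. On each face, the outward normal derivative of $f$ is at least $c/\epsilon$.
\end{Prop}

\begin{proof}
Write $\ell=\ell_J$ and put
$$\phi_0=\Big(\sum_a\frac1{z_a+\epsilon}\Big)^{-1},\quad\mu_a=\frac{\phi_0}{z_a+\epsilon},\quad L_a=d\log(z_a+\epsilon),\quad L=d\log\phi_0=\sum_a\mu_aL_a.$$
Then $\sum\mu_a=1$. Since $\HH z_a=O(\ell^{-2})$,
$$\HH\phi_0=\sum_a\mu_a\HH z_a-\mathcal C+O\Big(\frac\epsilon{\phi_0\ell^2}\Big),\qquad\mathcal C=2\Big(\sum_a\mu_aL_a^2-L^2\Big)\geq0.$$
Let $f=\tau(\epsilon/\phi_0)^{1/2}$, $\phi=e^{\lambda f}\phi_0$ and $b'=b-2+q\lambda$. The change \eqref{conf} equals
$$f\Big[\big(q\lambda-q-\tfrac34b'\big)L^2+\tfrac{b'}2\HH\phi_0+\big((\tfrac q2-\tfrac34)|L|^2+\tfrac12\tr\HH\phi_0\big)\bar g\Big]+O(f^2|L|^2).$$
Choose $\lambda$ so that the first coefficient is non-negative. We have $\langle L_a,L_{a'}\rangle=\delta_{aa'}\mu_a^2\phi_0^{-2}+O(\ell^{-2})$. So the coefficient of $\bar g$ is at least
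$$\phi_0^{-2}\Big((\tfrac q2+\tfrac14)\sum\mu_a^4-\sum\mu_a^3\Big)-C\ell^{-2}\geq c\phi_0^{-2}-C\ell^{-2},$$
because $q\geq2J$ and $J\sum\mu_a^4\geq\sum\mu_a^3$. For small $\tau$, the term $-\frac{b'}2f\mathcal C$ is absorbed by $q\mathcal C$. Hence
$$\Ric_q^\phi\geq\big(c\,r^{1/4}\ell^{-9/4}+cf\phi_0^{-2}-Cf\ell^{-2}-C\big)\bar g.$$
Where $\phi_0/\ell$ is small, the second term absorbs the third. Elsewhere $f\leq C(\delta r/\ell)^{1/2}$, and the first term absorbs it for small $\delta$. Finally, on the face $z_a=0$ the inward derivative of $\phi_0$ is $\mu_a^2\geq J^{-2}$.
\end{proof}

\section{Removing a set of codimension three}

In this section all constants are independent of $M$ and $\epsilon$.

\subsection{A radial profile}

\begin{Lem}\label{profile}
Let $d\geq2$, and let $\rho$ be the distance to a subspace of codimension $d+1$ in $\R^b$. For every sufficiently small $\gamma>0$ there are smooth functions $u,\varphi,w$ of $\rho\in[1,\infty)$, whose $i$-th derivatives are $O(\rho^{-\gamma-i})$ for $i\geq0$, such that the following hold.

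{\rm(6.1.1)} The metric $e^{2u}\big(dy^2+e^{2\varphi}(d\rho^2+\rho^2g_{S^d})\big)$ with the weight $e^w$ has $\Ric_q\geq c\rho^{-2-\gamma}$.

{\rm(6.1.2)} $u'<0$, $\ 0\leq-\rho\varphi'\leq1$, and $-u'(1)\geq4b+4$.
\end{Lem}

\begin{proof}
Let $j=b-d-1$, and let dots denote derivatives in $s=-\log\rho$. Put
$$x=\dot u,\qquad y=1-\dot u-\dot\varphi,\qquad z=-\dot w,\qquad\Pi=(d-1)y-jx+qz.$$
Up to the factor $(\rho e^{u+\varphi})^{-2}$, the axial, spherical and radial eigenvalues of $\Ric_q$ are
\begin{equation}\label{three}
-\dot x+\Pi x,\qquad d-1+\dot y-\Pi y,\qquad d\dot y-j(\dot x+xy+x^2)+q(\dot z+yz-z^2).
\end{equation}
We make them positive in three phases. Choose $\theta$ small, then $z_0$ large, then $y_0$ small.

For $s\leq0$ let
$$1-y=(1-y_0)e^{\gamma s},\qquad z=\theta y(1-y),\qquad x=\theta z.$$
Without the derivative terms, each expression in \eqref{three} is at least $\theta^2y_0^2(1-y)$. The derivative terms are $O(\gamma(1-y))$. This gives (6.1.1) on this range for small $\gamma$. Let $x_0=\theta^2y_0(1-y_0)$ be the final value of $x$.

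Next keep $x,y$ fixed and increase $z$ very quickly to $z_0$. The third expression is positive because $\dot z$ is large. The first two are positive because $\Pi>0$ and $\Pi y_0<1$.

Finally let
$$\dot z=2z^2,\qquad\dot x=zx,\qquad y=x_0+y_0-x,$$
until $x=4b+4$. On this interval $z=z_0(x/x_0)^2$. As $z_0$ is large and $q\geq2$, we have $\Pi\geq\frac32z$. So the first expression is at least $\Pi x/3$. The third is $qz^2-O(z)>0$. The second is at least $1+\Pi(x/3-x_0-y_0)$, which is positive when $x\geq3(x_0+y_0)$. Before that time $z\leq C(\theta)z_0$, so it is positive because $y_0$ is small.

The expressions \eqref{three} are affine in the derivatives. So we can mollify $(x,y,z)$ at the two corners and keep them positive. Throughout, $x>0$ and $0\leq1-x-y\leq1$. Integrate from $s=-\infty$, and rescale $\rho$ so that the last point is $\rho=1$.
\end{proof}

\subsection{The set to be removed}
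Take $\epsilon,C_1,C_2$ from Proposition~\ref{model}. For $j=1,2$ let $C_j^*\subset B$ be the dual complement of $C_j$. In $U$ it is the union of the closed cells of the grid $\epsilon\Z^k$ whose centers are not in $C_j$. Where $C_j=G$, it equals $S_0$. By (4.3.1) it has codimension at least $j+1$.

Put $X_i=x_i/\epsilon$ for $i\leq k$. Let $\omega'$ be a linear coordinate orthogonal to $\omega_J$ on the last sphere. Near one of the points $\omega'=\omega_J=0$, use the fiber coordinates $X_{k+1}=\psi_J\omega'/\epsilon$ and $X_{k+2}=z_J/\epsilon$. Let $\square$ be the unit square $[0,1]^2$ in these coordinates. Let $\partial'\square$ consist of its three sides that are not on the equator. Define
$$S=\Big(S_0\times\overline{S^2_+\setminus\square}\ \cup\ C_1^*\times\partial'\square\ \cup\ C_2^*\times\square\Big)\times(S^2_+)^{J-1}\subset\Omega.$$
This closed set has codimension at least three, and $\phi\asymp\epsilon$ on it.

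\begin{Prop}\label{cut}
For small $\epsilon$ there is a compact smooth domain $N\subset\Omega$, the complement of an open regular neighborhood of $S\cup\partial\Omega$, with the following property. We can change $g$ and $\phi$ by bounded factors, within distance $\epsilon$ of $S$, so that:

{\rm(6.2.1)} $\Ric_q^\phi\geq-C$ on $N$, and $\Ric_q^\phi\geq c\epsilon^{-2}$ within distance $c\epsilon$ of $\partial N$;

{\rm(6.2.2)} $\partial N$ is convex, with principal curvatures at least $c/\epsilon$;

{\rm(6.2.3)} $g$, $\log\phi$ and $\partial N$ have bounded geometry at scale $\phi$, and $\phi\asymp\epsilon$ on $\partial N$.
\end{Prop}

\begin{proof}
Rescale so that $\epsilon=1$, and extend $S$ by reflection in the faces. Near $S\cup\partial\Omega$ we have bounded geometry and $\Ric_q^\phi\geq c$.

\smallskip\noindent\emph{Step 1. Curvature.}
For $y\in S$, let $I(y)$ be the smallest set of indices such that, near $y$, membership in $S$ depends only on $X_{I(y)}$. These coordinates are integers at $y$, and $|I(y)|\geq3$. The strata of $S$ are the connected components of the sets on which $I(y)$ is constant. Around each point of $S$ there is a chart of definite size and bounded geometry in which $S$ is a union of grid cells.

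We treat the strata in order of decreasing $|I|$. At each stage let $\ell$ be a smooth, reflection-invariant function comparable to the minimum of $1$ and the distance to the earlier strata, with $|\nabla^i\ell|\leq C\ell^{1-i}$. Within distance $c\ell$ of a current stratum $\Sigma$, the set $S$ depends only on its coordinates $X_I$. Translate these to vanish on $\Sigma$. Let $(G_{ij})$ be the inverse of the Gram matrix of the $dX_i$, $i\in I$, for $\bar g$, and put $\rho_\Sigma^2=\sum G_{ij}X_iX_j$.

Choose $R$ and then $\delta$ small, depending on the earlier stages. A further parameter $\lambda\leq1$, common to all stages, is chosen last. Evaluate the functions of Lemma~\ref{profile} at $\rho_\Sigma/\delta\lambda$, using the same $\gamma$ at all stages. Cut them off on $R\ell/2\leq\rho_\Sigma\leq R\ell$, and call the results $u_\Sigma,\varphi_\Sigma,w_\Sigma$. Then make the following changes:
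\begin{itemize}
\item delete $\{\rho_\Sigma<\delta\lambda\}$;
\item stretch the orthogonal complement of $\ker dX_I$ by $e^{\varphi_\Sigma}$;
\item multiply the metric by $e^{2u_\Sigma}$ and the weight by $e^{w_\Sigma}$.
\end{itemize}
Tubes of the same stage are disjoint. A later tube can meet this one only if its index set lies in $I$. For such index sets the Gram matrix changes only by a scalar factor, so the frozen model at the later stage is again that of Lemma~\ref{profile}.

We claim that before each stage, on what remains near $S$, we have $\ell\geq c\lambda$, bounded derivatives at scale $\ell$, and
$$\Ric_q^\phi\geq c\lambda^\gamma\ell^{-2-\gamma}.$$
The constants here do not depend on $\lambda$. The claim holds at the start. Where $\rho_\Sigma\leq R\ell/2$, (6.1.1) and \eqref{freeze} show that the modification adds at least $(c-CR)(\delta\lambda)^\gamma\rho_\Sigma^{-2-\gamma}$. In the cut-off region it loses at most $C(R)(\delta\lambda)^\gamma\ell^{-2-\gamma}$. So the claim passes to the next stage.

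\smallskip\noindent\emph{Step 2. Convexity of the walls.}
Consider a point that remains after all stages and lies on a wall $\rho_\Sigma=\delta\lambda$. Write $\rho=\rho_\Sigma$. We compute $\Hess(\rho^2/2)$ in the final metric.

Derivatives of the cut-off functions contribute $O(\delta)$ for earlier stages and $O(\delta'^\gamma)$ for a later stage with parameter $\delta'$. The constants depend only on choices made before the parameter in question. The variation of $\bar g$ and $f$ contributes $O(\lambda)$. So all these terms can be made as small as we wish, and we omit them.

The index sets of the tubes through the point are nested. In linear coordinates adapted to them, $\rho=|x_I|$ and the metric is $\sum e^{2F_i}dx_i^2$. Then
$$\Hess\frac{\rho^2}2(V,V)=|V_I|^2-2\sum_{j\in I}x_jV_j\,dF_j(V)+\sum_ie^{2F_i}V_i^2\sum_{j\in I}e^{-2F_j}x_j\partial_jF_i.$$
For $j\in I$, the function $F_j$ is a common function $F_*$ plus the terms $\varphi_{\Sigma'}\geq0$ from those later strata whose index sets contain $j$.

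Let $V$ be tangent to the wall. Then $F_*$ drops out of the second term, which is at most $2b|V_I|^2$ by (6.1.2). In the third term every profile contributes non-positively. Since $\rho_{\Sigma'}\leq\rho/2$ for the later strata, $u_\Sigma$ alone contributes at most $-(2b+2)e^{-2F_*}|V|_g^2$. As $|V_I|^2\leq e^{-2F_*}|V|_g^2$, the Hessian is negative definite along the wall. So the wall is strictly convex.

The modifications are invariant under the reflections and commute with multiplication by $e^{2f}$. So the faces of $\Omega$ would be totally geodesic without that factor, and they are strictly convex with it. Now fix $\lambda$. All bounds are uniform from here on.

\smallskip\noindent\emph{Step 3. Smoothing the corners.}
Patch together the Euler fields $\sum_{i\in I}X_i\partial_i+\sum z_a\partial_{z_a}$ of small charts along $S\cup\partial\Omega$. The resulting field $\xi$ points uniformly inward at every wall and face.

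Let $t_\nu\geq0$ be the defining functions of the walls and faces. After composing with $1-e^{-\Lambda t}$, they are uniformly strictly concave where $t_\nu\leq\eta$. Take a smooth convex non-increasing function $\chi$ with $\chi(0)=2$ that vanishes on $[1,\infty)$. Put
$$N=\Big\{\sum_\nu\chi(t_\nu/\eta)\leq1\Big\}.$$
Boundedly many terms are non-zero at each point, and all of them decrease along $\xi$. So $\partial N$ is smooth and uniformly strictly convex, with bounded geometry. The field $\xi$ is also transverse to the boundary of a thin cubical neighborhood of $S\cup\partial\Omega$. Its flow identifies $N$ with the complement of that neighborhood.
\end{proof}

\subsection{Proof of the realization theorem}
Pull $E$ back to $B$ and to $N$. Let $\mathcal V\to N$ be its disc bundle. Then $\dim\partial\mathcal V=b+q=m+l$.

\begin{Lem}\label{diffeo}
$\partial\mathcal V$ is diffeomorphic to $M\times S^l$.
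\end{Lem}

\begin{proof}
The arc $\partial'\square$ divides $S^2_+$ into two discs. Split the complement of a regular neighborhood of $S\cup\partial\Omega$ accordingly. The two pieces collapse to $G$ and $C_2$, and their intersection collapses to $C_1$. By (4.3.2) and the topological invariance of torsion \cite{Cha}, there is a simple homotopy equivalence $M\to\mathcal V$ over $P$.

Since $\dim\mathcal V>2m+2$, we may take it to be an embedding. Since $N$ is stably parallelizable, $T\mathcal V$ is stably $E$. By Lemma~\ref{reduce}, the normal bundle of $M$ is stably trivial, and hence trivial. The map $\pi_1(\partial\mathcal V)\to\pi_1(\mathcal V)$ is an isomorphism because $q\geq2$. So the complement of a tubular neighborhood of $M$ is an $h$-cobordism with zero torsion, and the $s$-cobordism theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{real}]
The manifold $\partial\mathcal V$ is the sphere bundle of $E$ over $N$, with the fibers over $\partial N$ collapsed to points. Let $t$ be the distance to $\partial N$, on a collar of width $t_0=c\epsilon$. By (6.2.2), $\Hess t\leq-c/\epsilon$ along the level sets.

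Let $h_0=\Lambda^{-1}\sin\Lambda t$, where $\Lambda$ is a large multiple of $1/\epsilon$, and decrease $t_0$ to at most $1/\Lambda$. Then
$$-\HH h_0=\Lambda^2dt^2-\Lambda\cot(\Lambda t)\Hess t.$$
So $\Ric_q^{h_0}\geq c\epsilon^{-2}$ and $\Delta h_0\leq0$ on the collar.

Let $\eta$ be a small constant. Let $h$ be a regularized minimum of $h_0$ and $\eta\phi$, with smoothing width much less than $\eta\epsilon$. Thus $h=h_0$ near $\partial N$, and $h$ extends by $\eta\phi$ outside the collar. For some $\mu\in[0,1]$,
$$dh=(1-\mu)\,dh_0+\mu\eta\,d\phi,\qquad\Hess h\leq(1-\mu)\Hess h_0+\mu\eta\Hess\phi.$$
The tensor $h\Ric-q\Hess h$ is linear in $h$. So (6.2.1) gives $\Ric_q^h\geq-C$. By (6.2.3) we have $1-|\nabla h|\geq\mu/2$ and $\Delta h\leq C\mu\eta/\phi$. Also $h\leq\eta\phi$. Hence, for small $\eta$,
$$(q-1)\frac{1-|\nabla h|^2}{h^2}-\frac{\Delta h}h\geq0.$$

Fix a metric connection on $E\to B$, independent of $M$. Pull it back by the projection $N\to B$, modified in the collar so as to be independent of $t$ for $t\leq t_0/2$. Its curvature $\mathcal K$ satisfies $|\mathcal K|\leq C$ and $|\nabla\mathcal K|\leq C/\phi$. Give the sphere bundle the connection metric with fibers of radius $h$. By O'Neill's formulas, its Ricci tensor differs from that of the warped product by
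$$O\big(h^2|\mathcal K|^2+h|\nabla\mathcal K|+|\nabla h||\mathcal K|\big)=O(1).$$
So $\Ric\geq-C$.

It remains to make the metric smooth over $\partial N$. Write $g=dt^2+g_t$, and take $t_1>0$ very small, so that $h=h_0$ for $t\leq t_1$. Replace $g_t$ by $g_{\tau(t)}$. Here $\tau$ is smooth, even and convex, equals $t$ for $t\geq t_1$, and satisfies $\tau''+\tau'/t\geq c/t_1$ on $(0,t_1]$. Up to terms that stay bounded as $t_1\to0$, the tensor $\Ric_q^h$ there is
$$-\tfrac12\big(\tau''+q\tau'/t\big)\partial_tg_t-\tfrac12\tau''\tr(\partial_tg_t)\,dt^2+q\Lambda^2dt^2.$$
The omitted $dt^2$ term is $O(\epsilon^{-2})$, independently of $\Lambda$. Since $\partial_tg_t$ is negative definite, the tensor is positive. Also $\Delta h\leq0$ still holds. We now have a smooth metric on $\partial\mathcal V$ with $\Ric\geq-C$.

Fix an open subset of $\Omega$ whose closure lies over $B\setminus S_0$ and misses the faces. For small $\epsilon$ it lies in $N$, and there $g$ and $h$ are bounded below. So the volume is at least $c$.

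The metric $g$ is bounded above by a fixed metric on $\Omega$, and the fibers have bounded diameter. Two points of $N$ at distance $O(\epsilon)$ in $\Omega$ are joined in $N$ by a path of length $O(\epsilon)$. Indeed, the flow of $\xi$ moves them away from $S$, and $S$ is locally a grid subcomplex of codimension at least three. Since $N$ is $C\epsilon$-dense in $\Omega$, the diameter is at most $C$.

None of these constants depends on $M$ or $\epsilon$. After a fixed rescaling, Lemma~\ref{diffeo} gives the theorem.
\end{proof}

\end{document}
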